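# Pólya's inequalities up to a boundary term, and Weyl's law on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the Dirichlet and Neumann eigenvalue counting functions of an arbitrary bounded open set in $\mathbb R^d$ directly, without passing through eigenvalue sums. We obtain four results.

1. Pólya's Dirichlet inequality holds up to a factor $1.103$ in the plane and $1.316$ in every dimension. The Neumann inequality also holds up to a dimension-free factor.
2. Both Pólya inequalities hold with the sharp constant, up to an error bounded by the perimeter.
3. The Berezin–Li–Yau and Kröger inequalities hold with the sharp constant for a range of Riesz exponents below one.
4. Weyl's law holds on every bounded Lipschitz domain with the optimal remainder $O(\lambda^{(d-1)/2})$, without Courant's logarithm.

## 1. Introduction

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be bounded and open. The *index* of a Hermitian form is the supremum of the dimensions of the subspaces on which it is negative definite. Let $N^{\rm D}(\lambda)$ and $N^{\rm N}(\lambda)$ be the index of $\int_\Omega(|\nabla u|^2-\lambda|u|^2)$ on $H^1_0(\Omega)$ and on $H^1(\Omega)$. These are the numbers of Dirichlet and Neumann eigenvalues below $\lambda$. For rough sets $N^{\rm N}$ may be infinite. Put

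$$
L_{\gamma,d}=\int_{|\xi|<1}(1-|\xi|^2)^\gamma\frac{d\xi}{(2\pi)^d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)},\qquad W(\lambda)=L_{0,d}|\Omega|\lambda^{d/2}.
$$

Pólya's conjecture [19] states that $N^{\rm D}\le W\le N^{\rm N}$.

For general sets, the sharp constant is known only after averaging. For $\gamma>0$ define the Riesz means

$$
R_\gamma(\lambda)=\gamma\int_0^\lambda(\lambda-\mu)^{\gamma-1}N(\mu)\,d\mu=\sum_j(\lambda-\lambda_j)_+^\gamma .
$$

The inequalities of Berezin [2], Li–Yau [17] and Kröger [14] (see also [15]) state that

$$
R^{\rm D}_\gamma(\lambda)\le L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}\le R^{\rm N}_\gamma(\lambda)\qquad\text{for }\gamma\ge1. \tag{1}
$$

Ilyin and Laptev [10] proved analogues on spheres, again for $\gamma\ge1$, and deduced bounds on individual eigenvalues at the cost of a constant. All these proofs rest on the convexity of $x\mapsto x_+^\gamma$. Pólya's conjecture is the case $\gamma=0$. This paper goes past the convexity barrier for arbitrary Euclidean domains.

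### Best previous results

*Special domains.* Pólya's conjecture is known for tiling domains [19], for certain products [15] and for balls [5]. Tang and Wang [21] recently proved it for simply connected planar domains, assumed Lipschitz in the Neumann case. It remains open for general domains in every dimension $d\geq2$.

*Universal constants.* Inequality (1) gives $N^{\rm D}\le(1+2/d)^{d/2}W$ and $N^{\rm N}\ge\frac2{d+2}W$. Wang and Xie [22] improved the Dirichlet constant, in the plane from $2$ to $1.858$. Their sequel [23] refines the same Fourier argument further; the numbers quoted here are those of [22].

*Exponents below one.* Frank and Larson [7] proved (1) for some $\gamma<1$ on convex sets.

*Weyl remainders.* The estimate $N=W+O(\lambda^{(d-1)/2})$ was proved for smooth boundaries by Seeley [20]; see [11] for later work. For general Lipschitz domains, the best bound I know of is $O(\lambda^{(d-1)/2}\log\lambda)$. It goes back to Courant [4]; see Netrusov–Safarov [18] and Jiang–Lin [12]. On such domains the optimal order is known for Riesz means with $\gamma>0$ [6].

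### New results

Define

$$
\beta_d=\frac{2\,\Gamma(\frac d2+1)}{\sqrt\pi\,\Gamma(\frac{d+3}2)},\qquad \alpha_d=\frac{\sqrt d}2\Big(1+\frac1d\Big)^{(d+1)/2}\beta_d .
$$

**Theorem A.** *For every bounded open $\Omega\subset\mathbb R^d$ and every $\lambda>0$,*

$$
N^{\rm D}(\lambda)\le\alpha_d\,W(\lambda),\qquad N^{\rm N}(\lambda)\ge\max\{\beta_d,\tfrac14\}\,W(\lambda).
$$

*Moreover $\alpha_d<\sqrt{2e/\pi}<1.316$ for all $d$.*

| Bound on $N/W$ | $d=2$ | $d=3$ | $d=4$ | $d\to\infty$ |
|---|---|---|---|---|
| Dirichlet upper, Li–Yau | 2 | 2.152 | 2.25 | $e$ |
| Dirichlet upper, [22] | 1.858 | 2.037 | 2.155 | – |
| **Dirichlet upper, Theorem A** | **1.103** | **1.155** | **1.187** | **1.316** |
| Neumann lower, Kröger | 0.5 | 0.4 | 0.333 | 0 |
| **Neumann lower, Theorem A** | **0.848** | **0.75** | **0.679** | **0.25** |

In particular, the Dirichlet eigenvalues of every bounded planar domain, of any topology, satisfy

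$$
\lambda_j\ge\frac{\pi}{2\sqrt3}\cdot\frac{4\pi j}{|\Omega|},\qquad \frac\pi{2\sqrt3}=0.906\ldots
$$

Li–Yau gives the factor $0.5$, the paper [22] gives $0.538$, and Pólya conjectured $1$.

For the next result, let

$$
m(r)=\sup_{|h|\le r}|\Omega\setminus(\Omega+h)|,\qquad \Lambda(r)=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\le r\}.
$$

Then $m(r)\le|\Lambda(r)|$ and $m(r)\le\frac r2\operatorname{Per}(\Omega)$, where $\operatorname{Per}$ is the De Giorgi perimeter.

**Theorem B.** *There is $C_d$ such that for every bounded open $\Omega\subset\mathbb R^d$ and every $\lambda>0$,*

$$
N^{\rm D}(\lambda)\le W(\lambda)+C_d\,\lambda^{d/2}m(\lambda^{-1/2}),\qquad N^{\rm N}(\lambda)\ge W(\lambda)-C_d\,\lambda^{d/2}m(\lambda^{-1/2}).
$$

*In particular, both Pólya inequalities hold up to an error $C_d\operatorname{Per}(\Omega)\lambda^{(d-1)/2}$.*

**Theorem C.** *There is $\gamma_d<1$ such that both inequalities in (1) hold for all $\gamma\ge\gamma_d$, all bounded open $\Omega\subset\mathbb R^d$ and all $\lambda>0$.*

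**Theorem D.** *For every bounded open $\Omega\subset\mathbb R^d$ and every $\lambda>0$,*

$$
|N^{\rm D}(\lambda)-W(\lambda)|\le C_d\,\lambda^{d/2}\,|\Lambda(\lambda^{-1/2})|.
$$

*If $\Omega$ has Lipschitz boundary, then both $N^{\rm D}(\lambda)$ and $N^{\rm N}(\lambda)$ equal $W(\lambda)+O(\lambda^{(d-1)/2})$ as $\lambda\to\infty$.*

The order $\lambda^{(d-1)/2}$ cannot be improved for any Lipschitz domain, by the two-term asymptotics in [6].

Pólya's conjecture itself is not proved here, and I have not computed $C_d$ or $\gamma_d$.

### Method and credit

We treat one coordinate as time, as in the lifting arguments of Laptev [15] and Laptev–Weidl [16]. We then compare the eigenvalue problem with a linear Hamiltonian system, whose total rotation is controlled by the integral of a trace. Up to boundary terms, this trace is proportional to the volume of a slice of $\Omega$.

The one-dimensional tools are classical: monotonicity of Floquet multipliers, due to Krein, and matrix Prüfer angles (see [1]). Tang and Wang [21] also count phases of a unitary family through a trace. Their family is a holonomy around a planar boundary curve and differs from ours. Proposition 6 below is in the spirit of Frank–Larson–Pfeiffer [8]. The idea of trading a remainder in (1) for a lower exponent appears in [7].

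### Conventions

The letters $C,c$ denote positive constants depending only on $d$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm. We use two elementary facts about Hermitian forms:

- If $Q[u]\ge Q'[Lu]$ for a linear map $L$, then $\operatorname{ind}Q\le\operatorname{ind}Q'$.
- $\operatorname{ind}(Q_1+Q_2)\le\operatorname{ind}Q_1+\operatorname{ind}Q_2$.

## 2. Two oscillation lemmas

Throughout, $I=[t_0,t_1]$ and a prime denotes $d/dt$.

**Lemma 1.** *Let $A(t)$, $B(t)$ be bounded measurable Hermitian matrices on $I$, with $B(t)\ge\varepsilon>0$. Put*

$$
h[a]=\int_I\big(\langle B^{-1}a',a'\rangle-\langle Aa,a\rangle\big)\,dt .
$$

*(i) If $A=B$, the index of $h$ on $H^1_0(I)$ is at most $\frac1\pi\int_I\operatorname{Tr}B$.*

*(ii) If $A\le B$, the index of $h$ on $H^1(I)$ is at least $\frac1\pi\int_I\operatorname{Tr}A$.*

*Proof.* (i) Consider $\mathcal L_\varphi=-iB^{-1}\frac d{dt}$ with the boundary condition $a(t_1)=e^{i\varphi}a(t_0)$. It is self-adjoint with compact resolvent for the norm $\|a\|_B^2=\int\langle Ba,a\rangle$. Its domain contains $H_0^1$, where $h[a]=\|\mathcal L_\varphi a\|_B^2-\|a\|_B^2$. So, for every $\varphi$, the index is at most the number $n(\varphi)$ of eigenvalues of $\mathcal L_\varphi$ in $(-1,1)$.

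Let $U_s'=isBU_s$ with $U_s(t_0)=1$. The multiplicity of $s$ as an eigenvalue of $\mathcal L_\varphi$ equals that of $e^{i\varphi}$ as an eigenvalue of $U_s(t_1)$. This matrix is unitary and analytic in $s\in\mathbb R$, and

$$
-iU_s(t_1)^*\,\partial_sU_s(t_1)=\int_IU_s^*BU_s\,dt>0 .
$$

By analytic perturbation theory [13, Ch. II], its eigenvalues are $e^{i\theta_j(s)}$ with $\theta_j$ analytic and strictly increasing, and $\sum_j d\theta_j/ds=\int\operatorname{Tr}B$. Hence

$$
\frac1{2\pi}\int_0^{2\pi}n(\varphi)\,d\varphi=\frac1{2\pi}\sum_j\big(\theta_j(1)-\theta_j(-1)\big)=\frac1\pi\int_I\operatorname{Tr}B .
$$

(ii) For $\mu\ge0$ solve the matrix system

$$
X'=BY,\qquad Y'=(\mu-A)X,\qquad X(t_0)=1,\quad Y(t_0)=0 .
$$

Since

$$
(X^*Y)'=Y^*BY+X^*(\mu-A)X, \tag{2}
$$

the matrix $X^*Y$ is Hermitian. So $G:=X^*X+Y^*Y=(X\pm iY)^*(X\pm iY)$. This matrix is positive definite by uniqueness for the differential equation. Thus $U(t,\mu)=(X-iY)(X+iY)^{-1}$ is unitary.

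Moreover $\dim\ker(U(t_1,\mu)-1)=\dim\ker Y(t_1)$. This is the multiplicity of $-\mu$ as an eigenvalue of the operator defined by $h$ on $H^1(I)$.

Let $\Theta(t,\mu)$ be the continuous argument of $\det U$ with $\Theta(t_0,\mu)=0$. At $\mu=0$,

$$
\Theta'=2\operatorname{Tr}G^{-1}(Y^*X'-X^*Y')=2\operatorname{Tr}\big(B\,YG^{-1}Y^*+A\,XG^{-1}X^*\big).
$$

Adding the two identities $(X\pm iY)G^{-1}(X\pm iY)^*=1$ gives $XG^{-1}X^*+YG^{-1}Y^*=1$. Since $B\ge A$, we get $\Theta(t_1,0)\ge2\int\operatorname{Tr}A$.

Fix $\mu_0>\sup\|A\|$. For $\mu=\mu_0$ and $t>t_0$, (2) gives $X^*Y>0$. For $z=(X+iY)v\neq0$ we then have $\operatorname{Im}(z^*Uz)=-2v^*X^*Yv<0$. So the eigenvalues of $U(t,\mu_0)$ have arguments in $(-\pi,0)$. By continuity in $t$, these arguments sum to $\Theta(t,\mu_0)$.

We may therefore write the eigenvalues of $U(t_1,\mu)$, for $0\le\mu\le\mu_0$, as $e^{i\theta_j(\mu)}$ with $\theta_j$ continuous, $\theta_j(\mu_0)<0$ and $\sum_j\theta_j(\mu)=\Theta(t_1,\mu)$. On $(0,\mu_0)$, the function $\theta_j$ takes every value of $2\pi\mathbb Z$ lying in $[0,\theta_j(0))$. There are at least $\theta_j(0)/2\pi$ such values. Summing over $j$ gives at least $\Theta(t_1,0)/2\pi$ negative eigenvalues. ∎

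Now let $\mathcal H$ be a separable Hilbert space. Call a family of self-adjoint operators on $\mathcal H$, indexed by $t\in I$, *admissible* if it is weakly measurable and bounded in trace norm.

**Lemma 2.** *(i) Let $q(t)\ge0$ be admissible. Let $u\mapsto a_u$ be a linear map from a vector space $\mathcal V$ to $C^1(I;\mathcal H)$, with $a_u(t_0)=a_u(t_1)=0$. Let $T_t$ be Hermitian forms on $\mathcal V$, continuous in $t$, such that*

$$
2\operatorname{Re}\langle a_u'(t),b\rangle\le T_t[u]+\langle q(t)b,b\rangle\qquad\text{for all }u\in\mathcal V,\ b\in\mathcal H,\ t\in I. \tag{3}
$$

*Then the form $\int_I(T_t[u]-\langle qa_u,a_u\rangle)\,dt$ has index at most $\frac1\pi\int_I\operatorname{Tr}q$.*

*(ii) Let $B\ge0$ be bounded, injective and independent of $t$, and let $A(t)\le B$ be admissible. Consider the $H^1$ functions on $I$ whose values span a finite-dimensional subspace of $\operatorname{Ran}B$. On this space, the form $\int_I(\langle B^{-1}a',a'\rangle-\langle Aa,a\rangle)\,dt$ has index at least $\frac1\pi\int_I\operatorname{Tr}A$.*

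*Proof.* (i) We may assume that $\mathcal V$ is finite-dimensional and that the form is negative definite on it. By dominated convergence, it stays negative definite when $a_u$ is replaced by $Ea_u$, for a suitable finite-rank orthogonal projection $E$.

Put $B=EqE+\varepsilon$ on $\operatorname{Ran}E$. Taking $b=B^{-1}Ea_u'$ in (3) gives $\langle B^{-1}Ea_u',Ea_u'\rangle\le T_t[u]$. So the form of Lemma 1(i) satisfies $h[Ea_u]<0$ for $u\ne0$. Hence $\dim\mathcal V\le\frac1\pi\int\operatorname{Tr}B$. Let $\varepsilon\to0$.

(ii) Fix $\rho>1$. Round $B$ down to integer powers of $\rho^2$ by the functional calculus. This gives $B_\rho$ with $B_\rho\le B\le\rho^2B_\rho$. It has an orthonormal basis of eigenvectors, all lying in $\operatorname{Ran}B$. Let $E$ project onto the span of finitely many of them.

On functions with values in $\operatorname{Ran}E$, our form is at most $\rho h$, where $h$ is the form of Lemma 1 with coefficients $\rho^{-1}EAE\le\rho B_\rho E$. So the index is at least $\frac1{\pi\rho}\int\operatorname{Tr}EAE$. Let $E\to1$ and $\rho\to1$. ∎

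## 3. Proof of Theorem A

Replacing $\Omega$ by $\sqrt\lambda\,\Omega$ reduces each inequality in Theorems A–D to the case $\lambda=1$. From now on,

$$
Q[u]=\int_\Omega(|\nabla u|^2-|u|^2),\qquad W=W(1),\qquad m=m(1).
$$

Write $x=(t,y)\in\mathbb R\times\mathbb R^n$ with $n=d-1$, and choose $I$ with $\overline\Omega\subset(t_0,t_1)\times\mathbb R^n$. We view $u(t)=u(t,\cdot)$ as an element of $L^2(\mathbb R^n)$, with norm $\|\cdot\|$. We use the following notation.

- $\Omega_t=\{y:(t,y)\in\Omega\}$, and $P=P_t$ is multiplication by $1_{\Omega_t}$.
- A function of $p\in\mathbb R^n$ also denotes the corresponding Fourier multiplier in $y$.
- $\Pi=1_{\{|p|<1\}}$ and $\bar dp=(2\pi)^{-n}dp$.
- $\ell_\gamma=L_{\gamma,n}$, so that $W=\ell_{1/2}|\Omega|/\pi$ and $\beta_d=\ell_1/\ell_{1/2}$.

Traces are computed from the identity

$$
\|V(y)^{1/2}f(p)\|_2^2=\int V\,dy\int|f|^2\,\bar dp\qquad(V\ge0). \tag{4}
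$$

All families to which we apply Lemma 2 are weakly measurable by Fubini's theorem. They have trace norm at most a constant times $|\Omega_t|$, so they are admissible.

### The Dirichlet bound

For $s>0$ let $M_s=\frac1{2s}(1+s^2-|p|^2)_+$. Let $u\in C_c^\infty(\Omega)$. Then $Pu=u$ and also $Pu'=u'$. Expanding $\|PM_su-su\|^2\ge0$ gives

$$
\|PM_su\|^2\ge2s\langle M_su,u\rangle-s^2\|u\|^2\ge\|u\|^2-\|\nabla_yu\|^2 .
$$

Put $a=M_s^{1/2}u$ and $q=M_s^{1/2}PM_s^{1/2}$. Then $\langle qa,a\rangle=\|PM_su\|^2$, so

$$
Q[u]\ge\int_I\big(\|u'\|^2-\langle qa,a\rangle\big)\,dt .
$$

Because $Pu'=u'$,

$$
2\operatorname{Re}\langle a',b\rangle=2\operatorname{Re}\langle u',PM_s^{1/2}b\rangle\le\|u'\|^2+\langle qb,b\rangle .
$$

Lemma 2(i) and (4) now give

$$
N^{\rm D}(1)\le\frac{|\Omega|}\pi\int M_s\,\bar dp=\frac{(1+s^2)^{(d+1)/2}}{2s}\,\beta_dW .
$$

The choice $s^2=1/d$ gives $\alpha_d$.

Log-convexity of $\Gamma$ gives $\Gamma(\frac d2+1)^2\le\frac2{d+1}\Gamma(\frac{d+3}2)^2$. Hence $\alpha_d\le\sqrt{2/\pi}\,(1+1/d)^{d/2}<\sqrt{2e/\pi}$.

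### The Neumann bound

Let $\mathcal H=\operatorname{Ran}\Pi\subset H^1(\mathbb R^n)$. Define $F=F(t)$ on $\mathcal H$ by

$$
\langle Fv,v\rangle=\int_{\Omega_t}(|v|^2-|\nabla v|^2)\,dy .
$$

Then $F\le1$, and $\operatorname{Tr}F=\ell_1|\Omega_t|$ by (4). If $u\in H^1(I;\mathcal H)$, then $u|_\Omega\in H^1(\Omega)$ and

$$
Q[u|_\Omega]\le\int_I\big(\|u'\|^2-\langle Fu,u\rangle\big)\,dt . \tag{5}
$$

Lemma 2(ii) with $B=1$ and $A=F$ gives $N^{\rm N}(1)\ge\ell_1|\Omega|/\pi=\beta_dW$.

It remains to prove the dimension-free bound. In Fourier variables, $F$ has kernel $(1-p\cdot\tilde p)\,\widehat{1_{\Omega_t}}(p-\tilde p)$ for $|p|,|\tilde p|<1$. With $z=(p+\tilde p)/2$ we have $0\le1-p\cdot\tilde p\le2(1-|z|^2)$ there. By Plancherel's theorem, $\operatorname{Tr}F^2\le4\ell_2|\Omega_t|$.

For $s>0$ take $B=s$ and $A=F/s-F^2/(4s^3)$. Then $A\le B$, because $(F-2s^2)^2\ge0$. Also $A\le F/s$, so (5) and Lemma 2(ii) give

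$$
N^{\rm N}(1)\ge\frac{|\Omega|}\pi\Big(\frac{\ell_1}s-\frac{\ell_2}{s^3}\Big).
$$

Choose $s^2=3\ell_2/\ell_1$ and use the Cauchy–Schwarz inequality $\ell_{1/2}^2\le\ell_0\ell_1$. This yields

$$
\frac{N^{\rm N}(1)}W\ge\frac2{3\sqrt3}\,\frac{\ell_1}{\sqrt{\ell_0\ell_2}}=\frac2{3\sqrt3}\sqrt{\frac{n+4}{2(n+2)}}>\frac14 .\qquad∎
$$

## 4. Proof of Theorem B

The factor $\alpha_d$ arose because $M_s$ is larger than $(1-|p|^2)_+^{1/2}$. We now use the square root itself. This gives the exact Weyl term, together with commutator errors that are controlled by $m$.

### 4.1. Commutator estimates

Let $d\nu=(2\pi)^{-d}|\widehat{1_\Omega}(\zeta)|^2d\zeta$ on $\mathbb R^d$.

**Lemma 3.** *We have $m(r)\le2rm$ for $r\ge1$. There is $\varepsilon_0>0$, depending only on $d$, such that*

$$
\int\min(1,|\zeta|^{3/2})\,d\nu\le Cm,\qquad \nu(\{|\zeta|\ge\varepsilon_0\})\ge m/4 .
$$

*Proof.* By Plancherel's theorem,

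$$
|\Omega\setminus(\Omega+h)|=\tfrac12\|1_\Omega-1_{\Omega+h}\|_{L^1}=\int(1-\cos h\cdot\zeta)\,d\nu . \tag{6}
$$

The middle expression is subadditive in $h$, which gives $m(r)\le2rm$. Averaging (6) over $|h|\le r$ gives

$$
\int\min(1,r^2|\zeta|^2)\,d\nu\le Crm\qquad(r\ge1). \tag{7}
$$

The integral bound follows from (7) and the inequality

$$
\min(1,|\zeta|^{3/2})\le C\sum_{j\ge0}2^{-3j/2}\min(1,4^j|\zeta|^2).
$$

Finally, for $|h|\le1$ and $0<\varepsilon\le1$,

$$
1-\cos h\cdot\zeta\le2\cdot1_{\{|\zeta|\ge\varepsilon\}}+\varepsilon^2\min(1,|\zeta|^2/\varepsilon^2).
$$

So (6) and (7) give $m\le2\nu(\{|\zeta|\ge\varepsilon\})+C\varepsilon m$. Take $\varepsilon$ small. ∎

Fix a smooth radial function $0\le\phi\le1$ on $\mathbb R^n$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. Put

$$
\kappa=\big|1-|p|^2\big|^{1/2},\qquad M=\kappa\Pi,\qquad \widetilde M=\kappa\phi\,(1-\Pi).
$$

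For $f\in\{M,\widetilde M\}$, let $S_f=S_f(t)$ be the operator with Fourier kernel

$$
S_f(\tilde p,p)=\big(f(\tilde p)-f(p)\big)\,\widehat{1_{\Omega_t}}(\tilde p-p)\,\kappa(p)^{-1/2}.
$$

Thus $[f,P]v=S_f\,\kappa^{1/2}v$ for $v\in H^1(\mathbb R^n)$.

**Lemma 4.** *For $f\in\{M,\widetilde M\}$ we have $\|S_f(t)\|_2^2\le C|\Omega_t|$ and $\int_I\|S_f(t)\|_2^2\,dt\le Cm$.*

*Proof.* We have

$$
\|S_f(t)\|_2^2=\int w(\eta)\,|\widehat{1_{\Omega_t}}(\eta)|^2\,\bar d\eta,\qquad w(\eta)=\int\frac{|f(p+\eta)-f(p)|^2}{\kappa(p)}\,\bar dp .
$$

Let $\varrho(p)=\big|1-|p|\big|$, so that $\kappa\ge\varrho^{1/2}$. The integrals of $1/\kappa$ over balls of radius $2$ are uniformly bounded. Hence $w\le C$, which gives the first claim.

The function $f$ is $\frac12$-Hölder continuous, and $|\nabla f|\le C\varrho^{-1/2}$ off the unit sphere. Use the gradient bound when $|\eta|\le\varrho(p)/2$ and the Hölder bound otherwise. This gives

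$$
|f(p+\eta)-f(p)|^2\le C\min\big(|\eta|,\,|\eta|^2/\varrho(p)\big).
$$

For $|\eta|\le1$ only the region $|p|\le3$ contributes to $w$, so

$$
w(\eta)\le C\int_0^2\varrho^{-1/2}\min(|\eta|,|\eta|^2/\varrho)\,d\varrho\le C|\eta|^{3/2}.
$$

By Plancherel's theorem in $t$, we have $\int\|S_f\|_2^2\,dt=\int w(\eta)\,d\nu(\tau,\eta)$. Lemma 3 completes the proof. ∎

### 4.2. The main estimate

Theorem B is the case $V=0$ of the next proposition. The potential is needed for Theorem D.

**Proposition 5.** *Let $V$ be measurable, with $0\le V\le11\cdot1_\Omega$. Then*

$$
\operatorname{ind}_{H_0^1(\Omega)}\Big(Q[u]-\int V|u|^2\Big)\le W+C\Big(m+\int V\Big), \tag{8}
$$

$$
\operatorname{ind}_{H^1(\Omega)}\Big(Q[u]+\int V|u|^2\Big)\ge W-C\Big(m+\int V\Big). \tag{9}
$$

*Proof of (8).* It suffices to consider $u\in C_c^\infty(\Omega)$. For $v\in L^2(\mathbb R^n)$ write $v_-=\Pi v$ and $v_+=(1-\Pi)v$. Since $Pu=u$, we have $(1-P)Mu=[M,P]u$. Therefore

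$$
\|\nabla_yu\|^2-\|u\|^2=\|\kappa u_+\|^2-\|PMu\|^2-\|[M,P]u\|^2 .
$$

Put $\mathcal E[v]=\|[M,P]v\|^2+\|V^{1/2}v\|^2$, so that $\mathcal E[u]\le2\mathcal E[u_-]+2\mathcal E[u_+]$. Then $Q[u]-\int V|u|^2\ge Q_1[u]+Q_2[u]$, where

$$
Q_1[u]=\int_I\Big(\|u_-'\|^2+\tfrac12\|u_+'\|^2-\|PMu\|^2-2\mathcal E[u_-]\Big)dt,
$$

$$
Q_2[u]=\int_I\Big(\tfrac12\|u_+'\|^2+\|\kappa u_+\|^2-2\mathcal E[u_+]\Big)dt .
$$

*The index of $Q_1$.* Let $\mathcal H=\operatorname{Ran}\Pi$ and $a=M^{1/2}u=\kappa^{1/2}u_-$. Define $q(t)\geq 0$ on $\mathcal H$ by

$$
\langle qb,b\rangle=\|PM^{1/2}b\|^2+2\|S_Mb\|^2+2\|V^{1/2}\kappa^{-1/2}b\|^2 .
$$

The operator $V^{1/2}\kappa^{-1/2}\Pi$ is Hilbert–Schmidt by (4), because $1/\kappa$ is locally integrable. We have $\langle qa,a\rangle=\|PMu\|^2+2\mathcal E[u_-]$.

To check (3), let $b\in\mathcal H$ and $g=PM^{1/2}b$. The kernel of $S_M$ shows that $g_+=-(S_Mb)_+$. Using $Pu'=u'$, we get

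$$
\begin{aligned}
2\operatorname{Re}\langle a',b\rangle=2\operatorname{Re}\langle u',g\rangle&\le\|u_-'\|^2+\tfrac12\|u_+'\|^2+\|g\|^2+\|g_+\|^2\\
&\le\|u_-'\|^2+\tfrac12\|u_+'\|^2+\langle qb,b\rangle .
\end{aligned}
$$

Lemma 2(i), identity (4) and Lemma 4 give

$$
\operatorname{ind}Q_1\le\frac1\pi\int_I\operatorname{Tr}q\le\frac{\ell_{1/2}|\Omega|}\pi+C\Big(m+\int V\Big).
$$

The first term on the right is $W$.

*The index of $Q_2$.* This is a Birman–Schwinger type estimate. Let $\Pi_{10}=1_{\{|p|<10\}}$. Since $V\le11$, and $\kappa^2\ge99$ for $|p|\ge10$,

$$
2\|V^{1/2}v\|^2\le4\|V^{1/2}\Pi_{10}v\|^2+\tfrac12\|\kappa v\|^2 .
$$

Define

$$
K_tz=\big(\sqrt2\,S_Mz,\ 2V^{1/2}\Pi_{10}\kappa^{-1/2}z\big),\qquad \|v\|_*^2=\int_I(\|v'\|^2+\|\kappa v\|^2)\,dt.
$$

Then

$$
Q_2[u]\ge\tfrac12\|u_+\|_*^2-\int_I\|K_t\kappa^{1/2}u_+(t)\|^2dt,\qquad \int_I\|K_t\|_2^2\,dt\le C\Big(m+\int V\Big).
$$

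For $v=u_+$, integrate $\frac d{dt}\|\kappa^{1/2}v\|^2=2\operatorname{Re}\langle v',\kappa v\rangle$ from both ends of $I$. This gives $\|\kappa^{1/2}v(t)\|^2\le\frac12\|v\|_*^2$.

Suppose that $Q_2$ is negative definite on a subspace of dimension $J$. The map $u\mapsto u_+$ is injective there. Choose a basis $v_1,\dots,v_J$ of its image that is orthonormal for $\|\cdot\|_*$. By Bessel's inequality,

$$
\sum_j|\langle\kappa^{1/2}v_j(t),z\rangle|^2\le\tfrac12\|z\|^2\qquad\text{for all }z\in L^2(\mathbb R^n).
$$

Apply this to $z=K_t^*e$ and sum over $e$ in an orthonormal basis. We obtain

$$
\frac J2\le\sum_j\int_I\|K_t\kappa^{1/2}v_j(t)\|^2dt\le\frac12\int_I\|K_t\|_2^2\,dt .
$$

Hence $\operatorname{ind}Q_2\le C(m+\int V)$, and (8) follows.

*Proof of (9).* We first compare the operator $F$ of Section 3 with $M^2$. Let $D$ be the vector multiplier $p\,\phi(p)$. It is convolution with an odd Schwartz function $k$. Put $\bar P=1-P$ and

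$$
V_1(t,y)=\int|k(y-\tilde y)|\,\big|1_{\Omega_t}(y)-1_{\Omega_t}(\tilde y)\big|\,d\tilde y .
$$

Then $\int V_1\,dy\le C|\Omega_t|$. By Lemma 3, $\iint V_1\,dy\,dt\le2\int|k(h)|\,m(|h|)\,dh\le Cm$.

Let $v\in\mathcal H=\operatorname{Ran}\Pi$. Then $|Dv|=|\nabla v|$ and $D\bar Pv=\bar PDv-[D,P]v$. Hence

$$
\begin{aligned}
\|\bar P\nabla v\|^2&\le\|D\bar Pv\|^2+2\big|\langle\bar PDv,[D,P]v\rangle\big|\\
&\le\|D\bar Pv\|^2+\int V_1\,(|\nabla v|^2+|v|^2)\,dy .
\end{aligned}
$$

The last step uses the kernel of $[D,P]$ and the inequality $2|\nabla v(y)||v(\tilde y)|\le|\nabla v(y)|^2+|v(\tilde y)|^2$.

Next, $|p|^2\phi^2-1\le\widetilde M^2$ and $\widetilde Mv=0$. So

$$
\|D\bar Pv\|^2-\|\bar Pv\|^2\le\|\widetilde M\bar Pv\|^2=\|[\widetilde M,P]v\|^2 .
$$

Since $\langle Fv,v\rangle=\|Mv\|^2+\|\bar P\nabla v\|^2-\|\bar Pv\|^2$, we conclude that

$$
\langle Fv,v\rangle\le\|Mv\|^2+\mathcal G[v],\qquad \mathcal G[v]:=\|[\widetilde M,P]v\|^2+\int V_1\,(|\nabla v|^2+|v|^2)\,dy . \tag{10}
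$$

Define $A(t)$ on $\mathcal H$ by

$$
\langle Aa,a\rangle=\langle Fv,v\rangle-\mathcal G[v]-\|V^{1/2}v\|^2,\qquad a=M^{1/2}v .
$$

By (4) and Lemma 4, the right side is a signed sum of squared norms of Hilbert–Schmidt operators applied to $a$. So $A$ extends from $\operatorname{Ran}M^{1/2}$ to an admissible family on $\mathcal H$. By (10), $A\le M$.

The term $\langle Fv,v\rangle$ contributes

$$
|\Omega_t|\int_{|p|<1}\frac{1-|p|^2}{M}\,\bar dp=\ell_{1/2}|\Omega_t|
$$

to $\operatorname{Tr}A$. The other terms are bounded using (4) and Lemma 4. Therefore

$$
\frac1\pi\int_I\operatorname{Tr}A\ge W-C\Big(m+\int V\Big).
$$

Finally, let $a$ be as in Lemma 2(ii) with $B=M$, and put $u=M^{-1/2}a\in H^1(I;\mathcal H)$. By (5) and $\mathcal G\ge0$,

$$
Q[u|_\Omega]+\int V|u|^2\le\int_I\big(\langle M^{-1}a',a'\rangle-\langle Aa,a\rangle\big)\,dt .
$$

Lemma 2(ii) gives (9). ∎

## 5. Proof of Theorem C

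We first show that (1) with $\gamma=1$ has a surplus of the same order as the error in Theorem B.

**Proposition 6.** *We have $R_1^{\rm D}(1)\le L_{1,d}|\Omega|-cm$ and $R_1^{\rm N}(1)\ge L_{1,d}|\Omega|+cm$.*

*Proof.* In this proof, norms and inner products are those of $L^2(\Omega)$. Let $e_\xi=e^{i\xi\cdot x}|_\Omega$ and $\bar d\xi=(2\pi)^{-d}d\xi$. Plancherel's theorem reads $\int|\langle v,e_\xi\rangle|^2\,\bar d\xi=\|v\|^2$.

Put $\sigma^{\rm D}=L_{1,d}|\Omega|-R_1^{\rm D}(1)$ and $\sigma^{\rm N}=R_1^{\rm N}(1)-L_{1,d}|\Omega|$. We claim that in both cases

$$
2\sigma\ge\iint_{|\xi|<1<|\eta|}\omega(\xi,\eta)\,|\langle e_\xi,e_\eta\rangle|^2\,\bar d\xi\,\bar d\eta, \tag{11}
$$

where

$$
\omega^{\rm D}=\min(1-|\xi|^2,\,|\eta|^2-1),\qquad \omega^{\rm N}=\frac{(1-\xi\cdot\eta)^2}{|\eta|^2}.
$$

*Dirichlet case.* Let $E$ project onto the eigenfunctions with eigenvalue below $1$. Extending them by zero gives $R_1^{\rm D}(1)=\int(1-|\xi|^2)\|Ee_\xi\|^2\,\bar d\xi$. Hence

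$$
\sigma^{\rm D}=\int_{|\xi|<1}(1-|\xi|^2)\|(1-E)e_\xi\|^2\,\bar d\xi+\int_{|\eta|>1}(|\eta|^2-1)\|Ee_\eta\|^2\,\bar d\eta .
$$

We also have

$$
|\langle e_\xi,e_\eta\rangle|^2\le2|\langle(1-E)e_\xi,e_\eta\rangle|^2+2|\langle e_\xi,Ee_\eta\rangle|^2.
$$

Multiply by $\omega^{\rm D}$, integrate and use Plancherel's theorem. This gives (11).

*Neumann case.* Write $-\Delta^{\rm N}-1=H_+-H_-$ in terms of its positive and negative parts, and denote their forms by square brackets. Then $0\le H_-\le1$ and $0\le H_+[v]\le\|\nabla v\|^2$. Moreover,

$$
H_+[e_\xi,e_\eta]-H_-[e_\xi,e_\eta]=(\xi\cdot\eta-1)\langle e_\xi,e_\eta\rangle . \tag{12}
$$

We have $R_1^{\rm N}(1)=\operatorname{Tr}H_-=\int H_-[e_\xi]\,\bar d\xi$, which we may assume is finite. By (12) with $\eta=\xi$,

$$
\sigma^{\rm N}=\int_{|\xi|<1}H_+[e_\xi]\,\bar d\xi+\int_{|\eta|>1}H_-[e_\eta]\,\bar d\eta .
$$

Plancherel's theorem gives

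$$
\int|H_-[e_\xi,e_\eta]|^2\,\bar d\xi=\|H_-e_\eta\|^2\le H_-[e_\eta].
$$

For $v=\int\psi(\eta)e_\eta\,\bar d\eta$ with $\psi\in C_c(\mathbb R^d)$, the Cauchy–Schwarz inequality gives $|H_+[e_\xi,v]|^2\le H_+[e_\xi]\int|\eta|^2|\psi|^2\,\bar d\eta$. By duality,

$$
\int|\eta|^{-2}\,|H_+[e_\xi,e_\eta]|^2\,\bar d\eta\le H_+[e_\xi].
$$

Take the squared modulus in (12), divide by $|\eta|^2$ and integrate over $|\xi|<1<|\eta|$. The last two estimates give (11).

*Conclusion.* The right side of (11) equals $\int\widetilde\omega\,d\nu$, where

$$
\widetilde\omega(\zeta)=\int_{|\xi|<1<|\xi+\zeta|}\omega(\xi,\xi+\zeta)\,\bar d\xi .
$$

In both cases $\widetilde\omega$ is continuous and positive for $\zeta\ne0$. As $|\zeta|\to\infty$ it has a positive limit, namely $L_{1,d}$ or $\int_{|\xi|<1}\xi_1^2\,\bar d\xi$. So $\widetilde\omega\ge c$ on $\{|\zeta|\ge\varepsilon_0\}$, and Lemma 3 finishes the proof. ∎

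*Proof of Theorem C.* Let $\Phi(\mu)$ be either $W(\mu)-N^{\rm D}(\mu)$ or $N^{\rm N}(\mu)-W(\mu)$. For $0<\mu\le1$, Lemma 3 gives $\mu^{d/2}m(\mu^{-1/2})\le2m$. So Theorem B and Proposition 6 provide constants $C_1,c_1>0$, depending only on $d$, such that

$$
\Phi+C_1m\ge0\ \text{ on }(0,1],\qquad\int_0^1\Phi\,d\mu\ge c_1m .
$$

For $0<\gamma\le1$ we have $(1-\mu)^{\gamma-1}\ge1$. Therefore

$$
\begin{aligned}
\gamma\int_0^1(1-\mu)^{\gamma-1}\Phi\,d\mu&=\gamma\int_0^1(1-\mu)^{\gamma-1}(\Phi+C_1m)\,d\mu-C_1m\\
&\ge\big(\gamma(c_1+C_1)-C_1\big)m .
\end{aligned}
$$

The left side is $L_{\gamma,d}|\Omega|-R_\gamma^{\rm D}(1)$ or $R_\gamma^{\rm N}(1)-L_{\gamma,d}|\Omega|$. It is nonnegative whenever $\gamma_d\le\gamma\le1$, where $\gamma_d=C_1/(c_1+C_1)<1$. The range $\gamma>1$ is (1). ∎

## 6. Proof of Theorem D

Let $\Lambda=\Lambda(1)$, so that $m\le|\Lambda|$. Theorem B gives the upper bound for $N^{\rm D}$ and the lower bound for $N^{\rm N}$. It remains to prove the two opposite bounds.

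Let $\delta(x)=\operatorname{dist}(x,\partial\Omega)$ and $\vartheta=\frac\pi2\min\{1,(2\delta-1)_+\}$. Then $|\nabla\vartheta|\le\pi1_\Lambda$. For $u\in H^1(\Omega)$ put $u_1=u\sin\vartheta$ and $u_2=u\cos\vartheta$. Then $u_1\in H_0^1(\Omega)$, and $u_2$ vanishes outside $\Lambda$. The IMS localization formula [3] reads

$$
Q[u_1]+Q[u_2]=Q[u]+\int_\Omega|\nabla\vartheta|^2|u|^2 . \tag{13}
$$

**The Dirichlet lower bound.** Since $Q[u_2]\ge-\int_\Lambda|u|^2$ and $\pi^2+1<11$, formula (13) gives

$$
Q[u_1]\le Q[u]+11\int_\Lambda|u|^2 .
$$

Apply (9) with $V=11\cdot1_\Lambda$. This gives $N^{\rm D}(1)\ge W-C|\Lambda|$. After rescaling, the first assertion of Theorem D follows.

A bounded Lipschitz domain satisfies $|\Lambda(r)|=O(r)$ as $r\to0$. So only the Neumann upper bound is left.

**The Neumann upper bound.** Let $\Omega=\sqrt\lambda\,\Omega_0$, where $\Omega_0$ is a fixed bounded Lipschitz domain and $\lambda\ge1$. Implied constants may now depend on $\Omega_0$. By (13),

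$$
Q[u]\ge\Big(Q[u_1]-11\int_\Lambda|u_1|^2\Big)+\int_\Omega\big(|\nabla u_2|^2-11|u_2|^2\big).
$$

By (8), the first form on the right has index at most $W+C|\Lambda|=W+O(\lambda^{(d-1)/2})$.

For the second form, rescale an $H^1$ extension operator for $\Omega_0$ (see [9]). This gives a linear extension $v\mapsto\tilde v$ from $\Omega$ to $\mathbb R^d$ with

$$
\int_{\mathbb R^d}|\nabla\tilde v|^2\le C_0\int_\Omega(|\nabla v|^2+|v|^2),
$$

where $C_0$ does not depend on $\lambda\ge1$.

Fix $\varepsilon>0$ with $C_0\varepsilon^2\le\frac1{12}$. Since $\partial\Omega_0$ is Lipschitz, $\Lambda$ meets only $O(\lambda^{(d-1)/2})$ cubes of the grid of side $\varepsilon$. Suppose that $\tilde u_2$ has mean zero on each of these cubes. Poincaré's inequality then gives

$$
\int_\Omega|u_2|^2\le\varepsilon^2\int_{\mathbb R^d}|\nabla\tilde u_2|^2\le\frac1{12}\int_\Omega(|\nabla u_2|^2+|u_2|^2).
$$

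So the second form is nonnegative on a subspace of codimension $O(\lambda^{(d-1)/2})$. Hence the Neumann counting function of $\Omega_0$ satisfies

$$
N^{\rm N}(\lambda)\le L_{0,d}|\Omega_0|\lambda^{d/2}+O(\lambda^{(d-1)/2}).\qquad∎
$$
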